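\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}

\begin{document}

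\title[Growth of quasi-periodic focusing NLS solutions]{On the growth of
quasi-periodic solutions of the focusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing cubic nonlinear Schr\"odinger (NLS) equation on the
line with quasi-periodic initial data. For every Diophantine frequency vector
with at least two components, we prove that a generic analytic datum, whether
small or large, generates a global solution which is unbounded. Its modulus at
a fixed point exceeds any prescribed sublinear function of time along a
sequence of times. Thus the focusing analog of Deift's almost periodicity
conjecture fails generically, even in the small data regime in which the
conjecture holds for the Korteweg--de Vries and defocusing NLS equations.

The proof is based on the spectral theory of the associated non-self-adjoint
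Dirac-type operator. We construct a dense set of potentials whose spectrum,
outside a disk, consists of the real axis and one analytic arc crossing it,
and we show that the Baker--Akhiezer vector grows exponentially in time along
this arc.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}
iq_t+q_{xx}+2|q|^2q=0, \quad (x,t)\in\bbR^2, \label{1.1}
\end{equation}
was shown by Zakharov and Shabat \cite{ZS72} to be an isospectral deformation
of the non-self-adjoint Dirac-type operator
\begin{equation}
H=i\sigma_3\Big(\frac{d}{dx}-Q[q]\Big), \quad
Q[q]=\begin{pmatrix}0&q\\-\ol q&0\end{pmatrix}, \quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}, \label{1.2}
\end{equation}
in $L^2(\bbR;dx)^2$. Its algebro-geometric solutions associated with
nonsingular curves move on finite-dimensional isospectral tori, so they are
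bounded and quasi-periodic in $x$ and $t$ (see, e.g.,
\cite[Ch.\ 4]{BBEIM94}). A basic question about all soliton equations is how
much of this picture remains for general quasi-periodic data, whose curves
have infinite genus. For the Korteweg--de Vries (KdV) equation, Deift
\cite{De08} conjectured that almost periodic data evolve almost periodically
in time.

When the Lax operator is {\it self-adjoint}, the picture does remain valid for
small analytic quasi-periodic data with Diophantine frequencies. This was
proved by Binder, Damanik, Goldstein, and Luki\'c \cite{BDGL18} for KdV, by
Fillman, Li, Luki\'c, and Zhou \cite{FLLZ25} for the defocusing NLS equation,
and by Li and Luki\'c \cite{LL26} for the defocusing modified KdV equation.
Counterexamples have been found among rough data \cite{CKV24} and among smooth
limit-periodic data \cite{LP26}.

In the {\it non-self-adjoint} case, Batchenko and Gesztesy \cite{BG05} proved
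that the spectrum of a complex quasi-periodic algebro-geometric KdV potential
is its conditional stability set and consists of finitely many analytic arcs.
They named the focusing NLS hierarchy and the infinite genus limit as further
steps. For \eqref{1.1} with almost periodic data, local existence is due to Oh
\cite{Oh15}, and global flows without decay assumptions were recently
constructed by Kotani, Wang, Xu, and Zhang \cite{KWXZ26} (see also
\cite{DSS20}, \cite{Kl26}). We know of no result in the literature which
decides whether small smooth quasi-periodic data with Diophantine frequencies
lead to almost periodic, or even to bounded, solutions of \eqref{1.1}. We show
that generically they do not, and that the size of the data plays no role.

We need some notation. Let $\bbT^d=(\bbR/2\pi\bbZ)^d$, $d\geq2$, and suppose
that $\omega\in\bbR^d$ is Diophantine, that is,
\begin{equation}
|m\cdot\omega|\geq\gamma|m|^{-\tau}, \quad m\in\bbZ^d\backslash\{0\},
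\label{1.3}
\end{equation}
for some $\gamma>0$, $\tau\geq1$, where $|m|=\sum_j|m_j|$. For $h\geq0$ let
$\cA_h$ be the Banach algebra of complex-valued functions
$f(\theta)=\sum_m f_me^{im\cdot\theta}$ on $\bbT^d$ with
\begin{equation}
\|f\|_h=\sum_{m\in\bbZ^d}|f_m|e^{h|m|}<\infty. \label{1.4}
\end{equation}
Writing $\pa=\omega\cdot\nabla_\theta$, the solution of \eqref{1.1} with datum
$u_0(x\omega)$ is $q(x,t)=u(x\omega,t)$, where
\begin{equation}
iu_t+\pa^2u+2|u|^2u=0, \quad u(\cdot,0)=u_0. \label{1.5}
\end{equation}
Our main result, proved in Section \ref{s5}, is the following.

\begin{theorem}\label{t1.1}
Let $d\geq2$, $h>0$, and assume \eqref{1.3}. Let
$\Theta\colon[0,\infty)\to[1,\infty)$ satisfy $\Theta(t)=o(t)$ as
$t\to\infty$. Then for all $u_0$ in a dense $G_\delta$ subset of $\cA_h$ one
has:\\
$(i)$ The solution $u$ of \eqref{1.5} is global and belongs to
$C^\infty(\bbT^d\times\bbR)$.\\
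$(ii)$ For $x=0$, and for all $x$ in a dense $G_\delta$ subset of $\bbR$,
\begin{equation}
\limsup_{t\to+\infty}\frac{|q(x,t)|}{\Theta(|t|)}
=\limsup_{t\to-\infty}\frac{|q(x,t)|}{\Theta(|t|)}=\infty. \label{1.6}
\end{equation}
In particular, $q$ is unbounded and $q(0,\cdot)$ is not almost periodic.
\end{theorem}

Global existence and \eqref{1.6} are also generic in $C^\infty(\bbT^d)$ and in
$H^r(\bbT^d)$, $r>d/2$. Theorem \ref{t1.1} fails for $d=1$, where conservation
of mass and energy bounds $q$, and by \cite{FLLZ25} it fails for the
defocusing equation. It is a statement about Baire category: we make no claim
about any individual datum, or about almost every datum.

Theorem \ref{t1.1} comes from a construction of potentials which behave like
algebro-geometric ones for large values of the spectral parameter.

\begin{theorem}\label{t1.2}
Let $d\geq2$, $h>0$, and assume \eqref{1.3}. Then the set of $u_0$ with the
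following properties is dense in $\cA_h$:\\
$(i)$ Outside some disk centered at the origin, the spectrum of $H$ equals the
set of $z$ for which $H\psi=z\psi$ has a nontrivial bounded solution. It
consists of two real half-lines and one simple analytic arc which crosses the
real axis at a right angle.\\
$(ii)$ The solution of \eqref{1.5} is global.\\
$(iii)$ There are $\kappa>0$, times $t_l\to\infty$, and global smooth
solutions $u^{(l)}$ such that
\begin{equation}
\|u^{(l)}(\cdot,0)-u_0\|_h\leq e^{-\kappa t_l}, \quad
\max_{\theta\in\bbT^d}|u^{(l)}(\theta,t_l)|\geq\kappa t_l. \label{1.7}
\end{equation}
\end{theorem}

The mechanism is modulational instability. The arc in $(i)$ is created by
adding a very weak plane wave of high frequency. Since $\bbZ^d\cdot\omega$ is
dense in $\bbR$, the arc carries infinitely many unstable modes within the
given frequency module, and $N$ of them can be made to peak simultaneously
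after a time of order $N$. The difficulty is that this happens on top of an
arbitrary large solution, about whose long-time behavior we know nothing. We
overcome it by a mean value identity for the Baker--Akhiezer vector, which
holds at all times, and by a subharmonicity argument, which makes the
influence of the unknown part of the spectrum negligible.

Several ingredients have well-known sources. Unstable modes of plane waves
give the breathers of Akhmediev and Korneev \cite{AK86}. In the periodic case,
homoclinic orbits were obtained from Darboux transformations at nonreal double
points by Ercolani, Forest, and McLaughlin \cite{EFM90} and by Li and
McLaughlin \cite{LM94}; see also \cite{GS19}. That the amplitudes of
coalescing modes add up is familiar from the theory of rogue waves
\cite{BT17}, \cite{BLM20}, \cite{CS02}, and related numerical observations are
reported in \cite{AZ15}. Our iteration is a version of the scheme of Dinaburg
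and Sinai \cite{DS75}, with modifying terms in the sense of Moser
\cite{Mo67}. The mean value identity is a relative of those in \cite{JM82},
\cite{Ko84}, and \cite[Sect.\ 3]{BG05}. Baire's theorem was used to pass from
instability to generic unbounded orbits by Hani \cite{Ha14} and by G\'erard
and Grellier \cite{GG17}.

The paper is organized as follows. Section \ref{s2} collects known facts on
the zero-curvature representation and on Darboux transformations. In Section
\ref{s3} we construct the potentials of Theorem \ref{t1.2} and determine their
spectra outside a disk. Section \ref{s4} treats the time evolution of the
Baker--Akhiezer vector, and Section \ref{s5} completes the proofs of both
theorems. Appendix \ref{sA} contains two estimates for subharmonic functions,
and Appendix \ref{sB} illustrates the growth rate in the case of a plane wave.

\section{The focusing NLS equation, its zero-curvature representation, and
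Darboux transformations}\label{s2}

This section contains only standard material. Throughout the paper we make the
following assumption.

\begin{hypothesis}\label{h2.1}
Let $d\geq2$, $h>0$, and let $\omega\in\bbR^d$ satisfy \eqref{1.3}.
\end{hypothesis}

We give $\bbT^d$ its Haar probability measure and write $\langle f\rangle$ for
the mean of $f$ over $\bbT^d$. The operators $e^{it\pa^2}$ form a strongly
continuous group of isometries of the algebra $\cA_0$. Hence the contraction
principle yields, for $u_0\in\cA_0$, a unique maximal mild solution of
\eqref{1.5} with values in $\cA_0$ (cf.\ \cite{Oh15}). For each $t$, the set
of data whose solution exists up to time $t$ is open, and $u(\cdot,t)\in\cA_0$
depends continuously on $u_0$ there. Since the norms
$\|f\|_{(r)}=\sum_m(1+|m|)^r|f_m|$ satisfy
$\||f|^2f\|_{(r)}\leq C_r\|f\|_0^2\|f\|_{(r)}$, smooth data give smooth
solutions. The mean $\langle|u|^2\rangle$ is conserved.

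Introduce
\begin{align}
U(u,z)&=-iz\sigma_3+Q[u], \label{2.1}\\
V(u,z)&=-2iz^2\sigma_3+2zQ[u]+i\sigma_3\big(Q[\pa u]+|u|^2\big). \label{2.2}
\end{align}
Equation \eqref{1.5} says that $\pa-U$ and $\pa_t-V$ commute. For a smooth
solution $u$ define $T(\theta,t,z)$ by $\pa_tT=VT$, $T(\theta,0,z)=I$. Then
$T$ is entire in $z$, $\det T=1$, and
\begin{equation}
\pa T=U(u(\cdot,t),z)T-TU(u_0,z). \label{2.3}
\end{equation}
The Hermitian part of $V$ is $2\Im(z^2)\sigma_3+2i\Im(z)Q[u]$, and therefore
\begin{equation}
\|T(\theta,t,z)\|\leq
\exp\bigg(2|z|^2t+2|z|\int_0^tdt'\,|u(\theta,t')|\bigg), \quad t\geq0.
\label{2.4}
\end{equation}
We say that a $2\times2$ matrix function $F$ satisfies the {\it reality
condition} if $F(\ol z)^*F(z)=I$. This is the case for $T$. The reality
condition is equivalent to
\begin{equation}
\sigma_2\ol{F(z)}\sigma_2=\ol{\det F(z)}\,F(\ol z), \quad
\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix}. \label{2.5}
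\end{equation}

A smooth field of complex lines $\ell(\theta,t)\subset\bbC^2$ is called {\it
parallel at} $z$ if $\pa-U(u,z)$ and $\pa_t-V(u,z)$ map local sections of
$\ell$ to sections of $\ell$. We use the Darboux transformation in the
following form.

\begin{lemma}\label{l2.2}
Let $u\in C^\infty(\bbT^d\times\bbR)$ be a solution, let $z_1,\dots,z_N$ be
distinct points with $\Im(z_j)>0$, and let $\ell_j$ be parallel at $z_j$. Then
there is a matrix $D(\theta,t,z)=I+D_1(\theta,t)z^{-1}+O(z^{-2})$, smooth in
$(\theta,t)$ and rational in $z$ with poles only at the $\ol{z_j}$, such
that:\\
$(i)$ $D$ satisfies the reality condition, $\|D(z)\|\leq1$ for $\Im(z)>0$, and
\begin{equation}
\ker D(z_j)=\ell_j, \quad
\det D(z)=\beta(z)=\prod_{j=1}^N\frac{z-z_j}{z-\ol{z_j}}. \label{2.6}
\end{equation}
$(ii)$ $\hat u=u+2i(D_1)_{12}$ is a smooth global solution, and $D$
intertwines $\pa-U(u,z)$, $\pa_t-V(u,z)$ with $\pa-U(\hat u,z)$,
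$\pa_t-V(\hat u,z)$.\\
$(iii)$ If at some point $(\theta,t)$ all $\ell_j$ are spanned by
$(e^{i\alpha},1)^\top$, $\alpha\in\bbR$, then at this point
$\hat u=u+2e^{i\alpha}\sum_j\Im(z_j)$.
\end{lemma}
\begin{proof}
For $N=1$ let $\pi_1$ be the orthogonal projection onto $\ell_1$ and put
\[
D=I-\pi_1+\frac{z-z_1}{z-\ol{z_1}}\,\pi_1, \quad
\hat u=u+4\Im(z_1)(\pi_1)_{12}.
\]
Along each line $\theta+x\omega$ this is the classical dressing
transformation \cite{TU00}, \cite{ZS79}. For general $N$ one iterates, using
at the $j$th step the image of $\ell_j$ under the product of the previous
factors evaluated at $z_j$. In the situation of $(iii)$ all projections
coincide at the given point.
\end{proof}

\section{Quasi-periodic potentials which are algebro-geometric near
infinity}\label{s3}

In this section we perturb a trigonometric polynomial so that, for all large
complex $z$, its Dirac system becomes gauge equivalent to that of a plane
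wave.

Let $R\geq10$, choose $n\in\bbZ^d$ with $-n\cdot\omega\geq8R$, and set
\begin{equation}
\Lambda=-\tfrac12\,n\cdot\omega, \quad a=R^{-1}e^{-(h+2)|n|}, \quad
b(\theta)=ae^{in\cdot\theta}, \quad B(\theta,\zeta)=U(b(\theta),\zeta).
\label{3.1}
\end{equation}
Thus $\|b\|_{h+2}=R^{-1}$. In this section, constants $C$ are independent of
$R$ and $n$.

Let $\cX_{r,\rho}$ be the Banach algebra of $2\times2$ matrix functions
$F(\theta,\zeta)=\sum_mF_m(\zeta)e^{im\cdot\theta}$, holomorphic for
$|\zeta|>\rho$, with
\begin{equation}
\|F\|_{r,\rho}=\sum_{j,l=1}^2\sum_{m\in\bbZ^d}e^{r|m|}
\sup_{|\zeta|>\rho}|(F_m)_{jl}(\zeta)|<\infty. \label{3.2}
\end{equation}
Let $\cX^0_{r,\rho}$ be its traceless part, and let
$\cW_{r,\rho}\subset\cX^0_{r,\rho}$ consist of the sums of a function of
$\theta$ alone and of $\sigma_3$ times a scalar function of $\zeta$ alone.
Elements of $\cW_{r,\rho}$ will serve as corrections of the potential and of
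the spectral parameter. Finally, put $\cL Y=\pa Y-[B,Y]$.

\begin{lemma}\label{l3.1}
Assume Hypothesis \ref{h2.1} and let $R$ be sufficiently large. Let
$h+1\leq r\leq h+2$, $R\leq\rho\leq R+1$, and $0<\delta\leq1$. Then there are
linear maps $\Pi\colon\cX^0_{r,\rho}\to\cW_{r,\rho}$ and
$\cS\colon\cX^0_{r,\rho}\to\cX^0_{r-\delta,\rho+\delta}$ with
\begin{equation}
\cL\cS F=F-\Pi F, \quad \|\Pi\|\leq C, \quad \|\cS\|\leq C\delta^{-\tau}.
\label{3.3}
\end{equation}
\end{lemma}
\begin{proof}
We begin with a scalar problem. Given a bounded holomorphic $f$ on
$|\zeta|>\rho$ and $\xi\in\bbR$, we solve
\begin{equation}
(\zeta-\xi)y(\zeta)+w=f(\zeta), \quad w\in\bbC. \label{3.4}
\end{equation}
If $|\xi|\geq\rho+\delta/2$ we take $w=f(\xi)$, and the maximum principle
gives $|y|\leq2\|f\|_\infty/(|\xi|-\rho)$ on $|\zeta|>\rho$. Otherwise we take
$w=0$. In both cases $|w|\leq\|f\|_\infty$, and $|y|\leq4\|f\|_\infty/\delta$
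for $|\zeta|>\rho+\delta$.

Next, group the Fourier coefficients of $F$ into the triples
\[
(f_0,f_+,f_-)=\big((F_m)_{11},(F_{m+n})_{12},(F_{m-n})_{21}\big),
\quad m\in\bbZ^d,
\]
and do the same for $Y=\cS F$ and $W=\Pi F$. With $\mu=m\cdot\omega$ and
$k=\zeta-\Lambda$, the equation $\cL Y+W=F$ decouples into
\begin{equation}
i\mu y_0-a(y_++y_-)+w_0=f_0, \quad
i(\mu\pm2k)y_\pm+2ay_0+w_\pm=f_\pm. \label{3.5}
\end{equation}
Here $w_0,w_\pm$ must be constants, except that $w_0$ may depend on $\zeta$
when $m=0$. All estimates below refer to the weights $e^{r|m|}$,
$e^{r|m\pm n|}$ of \eqref{3.2}. Multiplication by $a$ between the
$0$-component and a $\pm$-component has norm at most $R^{-1}$, and
multiplication by $a^2$ between the two $\pm$-components has norm at most
$R^{-2}$.

{\it Case $m=0$.} Take $y_0=0$, obtain $y_\pm,w_\pm$ from \eqref{3.4} with
$\xi=\Lambda$, and define $w_0(\zeta)$ by the first equation in \eqref{3.5}.

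{\it Case $|\mu|\geq1$.} Take $w_0=0$ and $y_0=(f_0+a(y_++y_-))/(i\mu)$.
Dividing the other two equations by $\pm2i$ gives
\[
(k+X)\begin{pmatrix}y_+\\y_-\end{pmatrix}
+\frac1{2i}\begin{pmatrix}w_+\\-w_-\end{pmatrix}
=\frac1{2i}\begin{pmatrix}f_+-2af_0/(i\mu)\\-f_-+2af_0/(i\mu)\end{pmatrix},
\]
where
\[
X=\frac\mu2\sigma_3+\frac{a^2}{\mu}\begin{pmatrix}-1&-1\\1&1\end{pmatrix}.
\]
The constant matrix $X$ has the real eigenvalues $\pm(\mu^2/4-a^2)^{1/2}$. It
differs from $\mu\sigma_3/2$ by $O(R^{-2})$ in the weighted norm, so its
spectral projections are uniformly bounded. We apply \eqref{3.4} in each
eigenspace.

{\it Case $0<|\mu|<1$.} We first solve
\begin{equation}
-ik\varphi+w_0=f_0+a(v_++v_-), \quad
i(\mu\pm2k)v_\pm+w_\pm=f_\pm\mp a\varphi \label{3.6}
\end{equation}
for functions $\varphi,v_\pm$ and constants $w_0,w_\pm$. The three roots
$\Lambda$, $\Lambda\mp\mu/2$ exceed $\rho+1$. Hence the three divisions are
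bounded operations on the original domain $|\zeta|>\rho$, and a Neumann series
in the terms containing $a$ solves \eqref{3.6}. The norms of $\varphi$,
$k\varphi$, $v_\pm$, $w_0$, $w_\pm$ are at most $C$ times that of
$(f_0,f_+,f_-)$. Direct substitution shows that
\[
(y_0,y_+,y_-)=(0,v_+,v_-)+\frac{\varphi}{i\mu}(-ik,a,-a)
\]
solves \eqref{3.5}. The required bound follows from
$e^{-\delta|m|}/|\mu|\leq C\delta^{-\tau}$ and
$ae^{(r-\delta)|m\pm n|}\leq e^{(r-\delta)|m|}$.

Summing over $m$ proves the lemma.
\end{proof}

It is important that the bound for $\Pi$ involves no loss of domain.

\begin{theorem}\label{t3.2}
Assume Hypothesis \ref{h2.1} and let $u_*$ be a trigonometric polynomial.
There are $C_*,R_*$ such that for all $R\geq R_*$ and all $n$ as in
\eqref{3.1}, one can find $u_0\in\cA_h$, $G\in\cX_{h,R+1}$, and a holomorphic
function $\nu$ on $|\zeta|>R+1$ satisfying
\begin{align}
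&\pa G=U(u_0,z(\zeta))G-GB, \quad z(\zeta)=\zeta+\nu(\zeta), \label{3.7}\\
&\|u_0-u_*\|_h+\|G-I\|_{h,R+1}+\sup|\nu|\leq C_*/R. \label{3.8}
\end{align}
Moreover, $\det G=1$, $G$ satisfies the reality condition,
$\nu(\ol\zeta)=\ol{\nu(\zeta)}$, $G(\cdot,\infty)=I$, and $\nu(\infty)=0$.
\end{theorem}
\begin{proof}
Let $F^\sharp(\theta,\zeta)=-F(\theta,\ol\zeta)^*$. This isometric involution
preserves $\cW_{r,\rho}$ and commutes with $\cL$ and with conjugation by
matrices satisfying the reality condition. Put $\delta_j=2^{-j}$, $r_1=h+2$,
$\rho_1=R$, $r_{j+1}=r_j-\delta_j$, $\rho_{j+1}=\rho_j+\delta_j$. We construct
$W_j=W_j^\sharp\in\cW_{r_j,\rho_j}$, $F_j=F_j^\sharp\in\cX^0_{r_j,\rho_j}$,
and $G_j\in\cX_{r_j,\rho_j}$, of determinant one and satisfying the reality
condition, such that
\begin{equation}
G_j^{-1}(B+Q[u_*]+W_j)G_j-G_j^{-1}\pa G_j=B+F_j. \label{3.9}
\end{equation}
Since $\cL$ is a derivation, one has for all $Y,Z$
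\begin{equation}
e^{-Y}(B+Z)e^Y-e^{-Y}\pa e^Y
=B+e^{-Y}Ze^Y-\int_0^1d\sigma\,e^{-\sigma Y}(\cL Y)e^{\sigma Y}. \label{3.10}
\end{equation}

Let $R$ exceed $|m\cdot\omega|$ for all modes $m$ of $u_*$, and let
$Y_0=Y_0^\sharp$ be the off-diagonal matrix with
\[
(Y_0)_{12}=\sum_m\frac{(u_*)_me^{im\cdot\theta}}{i(m\cdot\omega+2\zeta)}.
\]
Then $\|Y_0\|_{r_1,\rho_1}\leq C/R$ and $\cL Y_0=Q[u_*]-[Q[b],Y_0]$. By
\eqref{3.10}, equation \eqref{3.9} holds with $W_1=0$, $G_1=e^{Y_0}$, and
$\|F_1\|_{r_1,\rho_1}\leq C/R$.

Suppose \eqref{3.9} holds with $G_j$ close to $I$, and let
$\eps_j=\|F_j\|_{r_j,\rho_j}$. Take $\Pi,\cS$ from Lemma \ref{l3.1} with
parameters $r_j,\rho_j,\delta_j$. A Neumann series gives
$F'\in\cX^0_{r_j,\rho_j}$ of norm at most $2\eps_j$ with
\[
F'+G_j^{-1}(\Pi F')G_j-\Pi F'=F_j.
\]
Then $W'=-\Pi F'$ and $Y=\cS F'$ satisfy $\cL Y=F_j+G_j^{-1}W'G_j$. This
remains true after replacing $W'$ and $Y$ by their averages with $(W')^\sharp$
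and $Y^\sharp$. Put $W_{j+1}=W_j+W'$ and $G_{j+1}=G_je^Y$. Applying
\eqref{3.10} with $Z=\cL Y$, we obtain \eqref{3.9} for $j+1$ and
\[
\|W'\|_{r_j,\rho_j}\leq C\eps_j, \quad
\|Y\|_{r_{j+1},\rho_{j+1}}\leq C2^{j\tau}\eps_j, \quad
\eps_{j+1}\leq C2^{j\tau}\eps_j^2.
\]
For large $R$, induction gives $\eps_j\leq\eps_12^{-(\tau+1)(j-1)}$ and
$\|G_j-I\|_{r_j,\rho_j}\leq C/R$. So the construction continues indefinitely
and converges in $\cX_{h+1,R+1}$.

The limit of $W_j$ has norm at most $C/R$ and is of the form
\[
-i\nu(\zeta)\sigma_3+iw_3(\theta)\sigma_3+Q[w(\theta)],
\]
where $w_3$ is real-valued, $\langle w_3\rangle=0$, and
$\nu(\ol\zeta)=\ol{\nu(\zeta)}$. By \eqref{1.3} there is a real-valued $\chi$
with $\pa\chi=w_3$ and $\|\chi\|_h\leq C/R$. Then
\[
G=e^{-i\chi\sigma_3}\lim_{j\to\infty}G_j, \quad u_0=e^{-2i\chi}(u_*+b+w)
\]
satisfy \eqref{3.7} and \eqref{3.8}.

Finally, expand \eqref{3.7} at $\zeta=\infty$. The terms of order $\zeta$ show
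that $G_\infty=G(\cdot,\infty)$ is diagonal, and the diagonal terms of order
one give $\pa G_\infty=-i\nu(\infty)\sigma_3G_\infty$. Being close to $I$, the
unitary matrix $G_\infty$ has a logarithm on $\bbT^d$. Taking means shows that
$\nu(\infty)=0$, and hence that $G_\infty$ is constant. Adding a real constant
of size $O(1/R)$ to $\chi$ makes $G_\infty=I$.
\end{proof}

Increasing $R_*$, we may assume by \eqref{3.8} and Cauchy's estimates that
$z(\cdot)$ is bi-Lipschitz on $|\zeta|\geq R+2$ and that its range there
contains $|z|\geq R+3$. Since $\nu(\infty)=0$, one has
$|\nu'(\zeta)|\leq C|\zeta|^{-2}$ for $|\zeta|\geq2R$. As $\nu$ is real on the
real axis, this gives
\begin{equation}
\Im(z(\Lambda+k))=\big(1+O(\Lambda^{-2})\big)\Im(k), \quad
|k|\leq\Lambda/2. \label{3.11}
\end{equation}

The plane wave system reduces to constant coefficients. Indeed, with
\begin{equation}
E(\theta)=\diag\big(e^{in\cdot\theta},1\big), \quad
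A(k)=\begin{pmatrix}-ik&a\\-a&ik\end{pmatrix}, \quad k=\zeta-\Lambda,
\label{3.12}
\end{equation}
one has $\pa E=BE-E(A+i\Lambda)$, and hence
\begin{equation}
\pa(GE)=U(u_0,z(\zeta))GE-GE(A(k)+i\Lambda). \label{3.13}
\end{equation}

\begin{lemma}\label{l3.3}
The potential $u_0$ of Theorem \ref{t3.2} has property $(i)$ of Theorem
\ref{t1.2}, with the disk $|z|<R+3$ and the arc
$\{z(\Lambda+i\eta)\,|\,-a\leq\eta\leq a\}$.
\end{lemma}
\begin{proof}
By \eqref{3.13}, the matrix $e^{i\Lambda x}(GE)(x\omega)$ conjugates
$d/dx-U(u_0(x\omega),z(\zeta))$ to $d/dx-A(k)$. This matrix, its inverse, and
their $x$-derivatives are bounded on $\bbR$. The eigenvalues of $A(k)$ are
$\pm i(k^2+a^2)^{1/2}$. Thus $d/dx-A(k)$ fails to be boundedly invertible, and
has a nontrivial bounded null solution, precisely when
$k\in\bbR\cup[-ia,ia]$. The angle is preserved because $z(\cdot)$ is
conformal.
\end{proof}

\section{The Baker--Akhiezer vector and its growth in time}\label{s4}

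We now fix $u_*$ and $R\geq R_*$ and take $n$ to be a multiple of
$(1,0,\dots,0)$, so that $\Lambda=|\omega_1||n|/2$. From here on, constants
$C$ may depend on $u_*,h,\omega,R$, but not on $n$. Constants $K$ may also
depend on $n$. Neither depends on $\theta$ or $t$. In particular,
\begin{equation}
a\geq e^{-C\Lambda}, \quad a^2\big(1+\ln(\Lambda/a)\big)\leq C. \label{4.1}
\end{equation}

We uniformize the curve $p^2=k^2+a^2$ by
\begin{equation}
k=\frac a2\Big(s-\frac1s\Big), \quad p=\frac a2\Big(s+\frac1s\Big), \quad
s\in\bbC\backslash\{0\}. \label{4.2}
\end{equation}
The sheet exchange is $s\mapsto s^*=-1/s$, and the unit circle lies over the
segment $k\in[-ia,ia]$. The vector $v(s)=(s,-i)^\top$ satisfies
$A(k)v(s)=-ip\,v(s)$. On the sheet $|s|>1$ one therefore has
\begin{equation}
A(k)P=-ipP\sigma_3, \quad
P=(1+s^{-2})^{-1/2}\begin{pmatrix}1&-i/s\\-i/s&1\end{pmatrix}. \label{4.3}
\end{equation}
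There $p-k=a/s$ and $|s|\geq|k|/a$.

The first assertion of the next lemma follows the loop group construction of
Segal and Wilson \cite{SW85}, in the form used by Terng and Uhlenbeck
\cite{TU98}.

\begin{lemma}\label{l4.1}
Let $u_0$ be as in Theorem \ref{t3.2}. Then the solution $u$ of \eqref{1.5} is
global and smooth. The matrix
\begin{equation}
G_t(\theta,\zeta)=T(\theta,t,z(\zeta))G(\theta,\zeta)E(\theta)
e^{-2t(\zeta+\Lambda)A(k)} \label{4.4}
\end{equation}
satisfies the reality condition, $|\det G_t|=1$, and for $t\geq0$,
$|\zeta|\geq R+2$,
\begin{equation}
\|G_t(\theta,\zeta)^{\pm1}\|\leq Ce^{CM(\theta,t)}, \quad
M(\theta,t)=t+\int_0^tdt'\,|u(\theta,t')|. \label{4.5}
\end{equation}
Moreover, $\langle M(\cdot,t)\rangle\leq Ct$.
\end{lemma}
\begin{proof}
For large $|z|$ put $g(\theta,z)=GEPE^{-1}$, using $z=z(\zeta)$ and the sheet
$|s|>1$. This matrix is holomorphic at infinity, equals $I$ there, has
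determinant one, and satisfies the reality condition. By \eqref{3.13} and
\eqref{4.3},
\begin{equation}
\pa g=U(u_0,z)g+i(p+\Lambda)g\sigma_3, \quad p+\Lambda-z=O(1/z). \label{4.6}
\end{equation}
On a large circle centered at $0$ consider the loop
\[
\Gamma(z)=e^{-i(zx+2z^2t)\sigma_3}g(\theta,z)^{-1}, \quad (x,t)\in\bbR^2.
\]
By Birkhoff's theorem \cite[Sect.\ 8.1]{PS86},
$g_-\Gamma=\diag(z^j,z^{-j})g_+$ for some integer $j\geq0$, where $g_+$ and
$g_-$ are holomorphic and invertible inside and outside the circle (including
$\infty$), respectively. On the set of loops with $j=0$, the factors
normalized by $g_-(\infty)=I$ are unique and depend smoothly on the loop.

Suppose $j>0$. The first rows $f_-$ of $z^{-j}g_-$ and $f_+$ of $g_+$ satisfy
$f_-\Gamma=f_+$. By the reality condition, the functions
$f_\pm(z)f_\pm(\ol z)^*$ agree on the circle. They define an entire function
vanishing at infinity, which is zero. Hence $f_+=0$ on a real interval, a
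contradiction. So $j=0$ for all $\theta,x,t$. By uniqueness the normalized
factors satisfy the reality condition.

Write $g_-=I+g_1/z+O(z^{-2})$ and $q^\theta(x,t)=2i(g_1)_{12}$. By the
Zakharov--Shabat dressing argument \cite{ZS79}, $q^\theta$ solves \eqref{1.1}
and $g_+$ solves both equations of its Lax pair. At $t=0$, equation
\eqref{4.6} shows that $g_+$ is the fundamental matrix $\Phi(x)$, $\Phi(0)=I$,
of the potential $u_0(\theta+x\omega)$, and that
\[
g_-=g(\theta+x\omega,z)\Delta(x), \quad
\Delta(x)=e^{-i(p+\Lambda-z)x\sigma_3}.
\]
Thus $q^\theta(x,0)=u_0(\theta+x\omega)$. The same formula shows that the loop
belonging to $(\theta+y\omega,x,t)$ is $\Delta(y)\Gamma\Phi(y)^{-1}$, where
$\Gamma$ belongs to $(\theta,x+y,t)$. The diagonal factor $\Delta(y)$ does not
affect $(g_1)_{12}$, so $q^{\theta+y\omega}(x,t)=q^\theta(x+y,t)$. Therefore
$u(\theta,t)=q^\theta(0,t)$ is a global smooth solution of \eqref{1.5}, and
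$T=g_+|_{x=0}$.

It follows that near infinity, with $x=0$,
\[
G_t=g_-E\,e^{2it[(\zeta+\Lambda)p-z^2]\sigma_3}P^{-1}, \quad
(\zeta+\Lambda)p=\zeta^2-\Lambda^2+(\zeta+\Lambda)a/s.
\]
Hence $G_t$, which is holomorphic for $|\zeta|>R+1$, is bounded at infinity.
On $|\zeta|=R+2$ one has $|\Im((\zeta+\Lambda)p)|\leq C$ and
$\|P^{\pm1}\|\leq C$. So \eqref{4.5} holds on this circle by \eqref{2.4} and
\eqref{4.4}, and outside it by the maximum principle. The bound for
$\langle M\rangle$ follows from conservation of $\langle|u|^2\rangle$.
\end{proof}

For $|k|\leq\Lambda/2$ we define the Baker--Akhiezer vector, with its
exponential factor in $x$ removed, by
\begin{equation}
\psi(\theta,t,s)=TGEv(s)=e^{-2it(\zeta+\Lambda)p}G_t(\theta,\zeta)v(s), \quad
\zeta=\Lambda+k(s). \label{4.7}
\end{equation}
By \eqref{2.3} and \eqref{3.13}, with $z=z(\zeta)$,
\begin{align}
&\pa\psi=\big(U(u,z)+i(p-\Lambda)\big)\psi, \quad \pa_t\psi=V(u,z)\psi,
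\label{4.8}\\
&\det\big(\psi(\theta,t,s),\psi(\theta,t,s^*)\big)
=-ie^{in\cdot\theta}(s+s^{-1}). \label{4.9}
\end{align}
On the unit circle the exponential in \eqref{4.7} grows at a rate of order
$a^2$. This is far smaller than the rate allowed for $G_t$ by \eqref{4.5}. The
improvement we need comes from the following conservation law.

\begin{lemma}\label{l4.2}
Let $|s|>1$, $|k|\leq\Lambda/2$, $\Im(k)\neq0$, and put
\[
\Xi(\theta,t,k)=\frac{|\psi_2(\theta,t,s)|^2}{|\psi(\theta,t,s)|^2}
+\frac{|\psi_1(\theta,t,s^*)|^2}{|\psi(\theta,t,s^*)|^2}.
\]
Then, for all $t$, with $d^2k$ denoting planar Lebesgue measure,
\begin{equation}
\langle\Xi(\cdot,t,k)\rangle=1-\frac{\Im(p)}{\Im(z)}, \quad
\int_{|k|\leq\Lambda/2}d^2k\,\langle\Xi(\cdot,t,k)\rangle\leq C. \label{4.10}
\end{equation}
\end{lemma}
\begin{proof}
The vector $\psi$ is smooth and nowhere zero on $\bbT^d$. Since $Q[u]$ is
skew-Hermitian, \eqref{4.8} gives
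\[
\pa\ln|\psi|=\Im(z)\frac{|\psi_1|^2-|\psi_2|^2}{|\psi|^2}-\Im(p).
\]
The left-hand side has mean zero. Using this at $s$ and at $s^*$, where $p$
changes sign, proves the identity. By \eqref{4.2},
$\Im(p)/\Im(k)=1-2/(1+|s|^2)$. Together with \eqref{3.11} this yields
$\langle\Xi\rangle\leq C\Lambda^{-2}+C\min(1,a^2/|k|^2)$. Now integrate and
use \eqref{4.1}.
\end{proof}

\begin{theorem}\label{t4.3}
Let $0<\eps<1$. If $|n|$ is sufficiently large, then for every sufficiently
large $t$ there is a set $\Omega_t\subset\bbT^d$ of measure at least $1-\eps$
such that
\begin{equation}
|\psi(\theta,t,e^{i\vartheta})|\geq e^{a^2t/2}, \quad
\theta\in\Omega_t, \; \pi/6\leq\vartheta\leq\pi/3. \label{4.11}
\end{equation}
\end{theorem}
\begin{proof}
By Lemmas \ref{l4.1} and \ref{l4.2} and Chebyshev's inequality, there is a set
$\Omega_t$ of measure at least $1-\eps$ on which
\begin{equation}
M(\theta,t)\leq Ct/\eps, \quad
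\operatorname{area}\{k\,|\,|k|\leq\Lambda/2,\ \Xi(\theta,t,k)>1/4\}
\leq C/\eps. \label{4.12}
\end{equation}
Fix $\theta\in\Omega_t$. For $|k(s)|\leq\Lambda/2$ consider the continuous
subharmonic function
\[
f(s)=\ln|G_t(\theta,\Lambda+k(s))v(s)|-\tfrac12\ln|s|.
\]
By \eqref{4.5} and \eqref{4.12},
\begin{equation}
|f(s)|\leq Ct/\eps+K. \label{4.13}
\end{equation}
One has $k(-1/\ol s)=\ol{k(s)}$ and
$\sigma_2\ol{v(s)}=-\ol s\,v(-1/\ol s)$. Hence \eqref{2.5} implies
\begin{equation}
f(-1/\ol s)=f(s). \label{4.14}
\end{equation}

The function
\[
\phi(k)=f(s)+f(s^*)=\ln\big(|\psi(\theta,t,s)|\,|\psi(\theta,t,s^*)|\big)
\]
is continuous and subharmonic in the disk $|k|\leq\Lambda/2$, the points
$\pm ia$ being removable. By \eqref{4.9},
\begin{equation}
\phi(k)\geq\ln|s+s^{-1}|. \label{4.15}
\end{equation}
Where $\Xi\leq1/4$, the unit vectors in the directions of $\psi(s)$ and
$\psi(s^*)$ have a determinant of modulus at least $1/2$. There \eqref{4.9}
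gives $\phi(k)\leq\ln(2|s+s^{-1}|)\leq K_0$, with $K_0$ independent of
$\theta$ and $t$. So the set where $\phi>K_0$ has area at most $C/\eps$. Lemma
\ref{lA.1}, applied to $\phi-K_0$, and \eqref{4.13} yield
\begin{equation}
\phi(k)\leq2^{-\eps\Lambda^2/C}\,Ct/\eps+K, \quad |k|\leq\Lambda/4.
\label{4.16}
\end{equation}
By \eqref{4.1}, $2^{-\eps\Lambda^2/C}\leq a^2/\Lambda^2$ once $|n|$ is large.

Now let $S=\Lambda/(4a)$. The annulus $S^{-1}\leq|s|\leq S$ lies over
$|k|\leq\Lambda/4$. Lemma \ref{lA.2}, together with \eqref{4.13},
\eqref{4.14}, and \eqref{4.16}, gives
\begin{equation}
f(s)\leq\frac{Ca^2t}{\eps\Lambda^2}+K\leq\frac{a^2t}4+K, \quad |s|=1,
\label{4.17}
\end{equation}
again for large $|n|$.

Finally, let $s=e^{i\vartheta}$ with $\pi/6\leq\vartheta\leq\pi/3$. Then
$|s+s^{-1}|\geq1$, so $f(s)\geq-f(s^*)$ by \eqref{4.15}. Moreover,
$k=ia\sin\vartheta$ and $p=a\cos\vartheta$. By \eqref{4.7} and \eqref{4.17},
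\[
\ln|\psi(\theta,t,s)|=a^2t\sin(2\vartheta)+f(s)
\geq\Big(\frac{\sqrt3}2-\frac14\Big)a^2t-K.
\]
This proves \eqref{4.11} for large $t$.
\end{proof}

\section{Solutions of large amplitude}\label{s5}

In this section we use $N$ points of the nonreal spectral arc to produce an
amplitude of order $N$ at a time of order $N$. We keep the notation of Section
\ref{s4} and fix $\eps$ and $n$ as in Theorem \ref{t4.3}. The constants $K$ do
not depend on $N$.

\begin{theorem}\label{t5.1}
There are $\kappa>0$ and $t_l\to\infty$ such that for every $l$ and every
$\theta_0\in\Omega_{t_l}$ there is a global smooth solution $\tilde u$ with
\begin{equation}
\|\tilde u(\cdot,0)-u_0\|_h\leq e^{-\kappa t_l}, \quad
|\tilde u(\theta_0,t_l)|\geq\kappa t_l. \label{5.1}
\end{equation}
\end{theorem}
\begin{proof}
{\it Step 1: Choice of spectral points.} Let $L$ be a large denominator of a
convergent of the irrational number $\omega_2/\omega_1$. The numbers
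$j_1\omega_1+j_2\omega_2$ with $j_1\in\bbZ$, $1\leq j_2\leq L$, are
$|\omega_1|/(2L)$-separated and meet every interval of length
$3|\omega_1|/L$. List those in $[a,\sqrt3\,a]$ in increasing order as
\begin{equation}
m_j\cdot\omega=2a\cos\vartheta_j, \quad
\pi/6\leq\vartheta_j\leq\pi/3, \quad j=1,\dots,N, \label{5.2}
\end{equation}
with $m_j\in\bbZ^d$. Then $L/K\leq N\leq KL$ and $|m_j|\leq KN$. The points
$z_j=z(\Lambda+ia\sin\vartheta_j)$ satisfy
\begin{equation}
\Im(z_j)\geq a/4, \quad |z_j-z_{j'}|\geq|j-j'|/(KN), \quad
|z_j-\ol{z_{j'}}|\leq K. \label{5.3}
\end{equation}
Since $\prod_{j'\neq j}|j-j'|\geq2^{1-N}(N-1)!$, the Blaschke product in
\eqref{2.6} obeys
\begin{equation}
|\beta'(z_j)|\geq e^{-KN}. \label{5.4}
\end{equation}

The map $s\mapsto z(\Lambda+k(s))$ is biholomorphic near the arc
$\{e^{i\vartheta}\,|\,\pi/6\leq\vartheta\leq\pi/3\}$. Denote its inverse by
$s(z)$ and put $\psi^+(z)=\psi(\theta,t,s(z))$,
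$\psi^-(z)=\psi(\theta,t,s(z)^*)$.

{\it Step 2: Two Darboux transformations.} By \eqref{4.8}, the line spanned by
$\psi^+(z_j)$ is parallel at $z_j$. Let $D$ and $\hat u$ be given by Lemma
\ref{l2.2} for these lines. The vectors
\begin{equation}
\varphi_j^+=\lim_{z\to z_j}\frac{D(z)\psi^+(z)}{z-z_j}, \quad
\varphi_j^-=D(z_j)\psi^-(z_j) \label{5.5}
\end{equation}
satisfy \eqref{4.8} for $\hat u$, with $z=z_j$ and $p=\pm a\cos\vartheta_j$,
respectively. They are linearly independent, because
\begin{equation}
\det(\varphi_j^+,\varphi_j^-)=\beta'(z_j)\det(\psi^+(z_j),\psi^-(z_j)).
\label{5.6}
\end{equation}
By \eqref{5.2}, $e^{-im_j\cdot\theta}\varphi_j^+$ and $\varphi_j^-$ satisfy
the same pair of equations. Thus, for each $c\in\bbC^N$, the lines
\begin{equation}
\ell_j^c=\bbC\big(\varphi_j^-+c_je^{-im_j\cdot\theta}\varphi_j^+\big)
\label{5.7}
\end{equation}
are parallel at $z_j$ for $\hat u$. A second application of Lemma \ref{l2.2}
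gives a matrix $D_c$ and a global smooth solution $u_c$.

{\it Step 3: The size of the perturbation at $t=0$.} The rational matrix
$\cG=\beta^{-1}D_cD$ has determinant one, satisfies the reality condition, and
equals $I$ at infinity. Its poles in the upper half-plane are simple and lie
among the $z_j$. Putting $z_{N+j}=\ol{z_j}$ and using \eqref{2.5}, we obtain
\begin{equation}
\cG(z)=I+\sum_{j=1}^{2N}\frac{Z_j}{z-z_j}, \quad
u_c-u=2i\sum_{j=1}^{2N}(Z_j)_{12}. \label{5.8}
\end{equation}
For $j\leq N$, both $\cG\psi^+$ and
$\cG\big(\psi^-+c_je^{-im_j\cdot\theta}(z-z_j)^{-1}\psi^+\big)$ are
holomorphic at $z_j$, the latter because $\ker D_c(z_j)=\ell_j^c$. In other
words, $\cG(I+J_j)$ is holomorphic at $z_j$, where
\[
J_j(z)=\frac{c_je^{-im_j\cdot\theta}}{z-z_j}\,
\Psi(z)\begin{pmatrix}0&1\\0&0\end{pmatrix}\Psi(z)^{-1}, \quad
\Psi=(\psi^+,\psi^-).
\]
By \eqref{2.5}, the same holds at $z_{N+j}$ with
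$J_{N+j}(z)=\sigma_2\ol{J_j(\ol z)}\sigma_2$. Let $\gamma_j$ be circles about
the $z_j$, of common radius $1/(KN)$, bounding disjoint disks. Taking residues
gives the linear system
\begin{equation}
Z_j=-\frac1{2\pi i}\oint_{\gamma_j}dz\,
\bigg(I+\sum_{j'=1}^{2N}\frac{Z_{j'}}{z-z_{j'}}\bigg)J_j(z), \quad
j=1,\dots,2N. \label{5.9}
\end{equation}

At $t=0$, Theorem \ref{t3.2} and \eqref{4.9} show that the entries of
$\Psi^{\pm1}$ have norm at most $K$ in $\cA_h$. Hence
$\|J_j\|_h\leq e^{KN}|c|$ on $\gamma_j$, where $|c|=\max_j|c_j|$. With respect
to the norm $\sum_j\|Z_j\|_h$, the linear part of \eqref{5.9} has norm at most
$2Ne^{KN}|c|$. If this is at most $1/2$, then \eqref{5.9} has a unique
solution over $\cA_h$. It also has a unique solution for each fixed
$\theta\in\bbT^d$, so these solutions agree. After enlarging $K$, \eqref{5.8}
gives
\begin{equation}
\|u_c(\cdot,0)-u_0\|_h\leq e^{KN}|c| \quad\text{if}\quad |c|\leq e^{-KN}.
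\label{5.10}
\end{equation}

{\it Step 4: Choice of $c$.} Let $t$ be large and $\theta_0\in\Omega_t$. We
evaluate everything at $(\theta_0,t)$. The number
$d_j=|\det(\psi^+(z_j),\psi^-(z_j))|$ is at most $2$. The contraction $D(z_j)$
annihilates $\psi^+(z_j)$. So $|\varphi_j^-|$ is at most the length of the
component of $\psi^-(z_j)$ orthogonal to $\psi^+(z_j)$, which is
$d_j/|\psi^+(z_j)|$. By \eqref{5.6}, \eqref{5.4}, and \eqref{4.11},
\begin{equation}
\frac{|\varphi_j^-|}{|\varphi_j^+|}
\leq\frac{|\varphi_j^-|^2}{|\beta'(z_j)|d_j}
\leq\frac{2}{|\beta'(z_j)|\,|\psi^+(z_j)|^2}\leq2e^{KN-a^2t}. \label{5.11}
\end{equation}

Choose a closed interval of length $\pi$ on which
$\Re(e^{-i\alpha}\hat u(\theta_0,t))\geq0$, and take $N+1$ values of $\alpha$
in it with spacing $\pi/N$. On unit vectors, $|\det(\cdot,\cdot)|$ is the
chordal metric of the projective line. In this metric the vectors
$e_\alpha=2^{-1/2}(e^{i\alpha},1)^\top$ are at mutual distance at least
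$\sin(\pi/(2N))\geq1/N$. Hence one of them satisfies
$|\det(\varphi_j^+,e_\alpha)|\geq|\varphi_j^+|/(2N)$ for all $j=1,\dots,N$.
Define
\[
c_j=-e^{im_j\cdot\theta_0}
\frac{\det(\varphi_j^-,e_\alpha)}{\det(\varphi_j^+,e_\alpha)}.
\]
Then $|c|\leq4Ne^{KN-a^2t}$ by \eqref{5.11}, and all the lines \eqref{5.7} are
spanned by $e_\alpha$ at $(\theta_0,t)$. Lemma \ref{l2.2}\,$(iii)$ and
\eqref{5.3} give
\begin{equation}
|u_c(\theta_0,t)|
=\bigg|\hat u(\theta_0,t)+2e^{i\alpha}\sum_{j=1}^N\Im(z_j)\bigg|
\geq\frac{aN}2. \label{5.12}
\end{equation}

Take $t=K_1N$, with $K_1$ so large that \eqref{5.10} applies and gives
$\|u_c(\cdot,0)-u_0\|_h\leq e^{-N}$. As $L$ runs through the large
denominators of convergents, we obtain \eqref{5.1} with $\kappa=a/(2K_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
Trigonometric polynomials are dense in $\cA_h$, and $R$ in \eqref{3.8} may be
taken arbitrarily large. Items $(i)$, $(ii)$, and $(iii)$ follow from Lemma
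\ref{l3.3}, Lemma \ref{l4.1}, and Theorem \ref{t5.1}, respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
For $j\in\bbN$ let $\cU_j\subset\cA_0$ be the set of data for which there is a
$t\geq j$ such that the solution exists on $[0,t]$ and
$|u(0,t)|>j\Theta(t)$. By Section \ref{s2}, $\cU_j$ is open.

Let $u_*$ be a trigonometric polynomial and $\eta>0$. Choose an open
neighborhood $O$ of $0\in\bbT^d$ such that
$\|u_*(\cdot+\theta)-u_*\|_h<\eta$ for $\theta\in O$. Let $\eps$ be smaller
than the measure of $O$. Choose $R$ with $C_*/R<\eta$, and then $n$ as in
Theorem \ref{t4.3}. For each $l$ there is a point
$\theta_0\in O\cap\Omega_{t_l}$. Let $\tilde u$ be given by Theorem
\ref{t5.1}. For large $l$ the datum $\tilde u(\cdot+\theta_0,0)$ is within
$3\eta$ of $u_*$ in $\cA_h$, and it lies in $\cU_j$ because $\Theta(t)=o(t)$.
Thus $\cU_j\cap\cA_h$ is open and dense in $\cA_h$.

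By Baire's theorem, $\cU=\cA_h\cap\bigcap_j\cU_j$ is a dense $G_\delta$ set.
For data in $\cU$ the solution exists for all $t\geq0$ and
$\limsup_{t\to+\infty}|q(0,t)|/\Theta(t)=\infty$. Translations of $\bbT^d$ and
the map $u(\theta,t)\mapsto\ol{u(\theta,-t)}$ are symmetries of \eqref{1.5},
and they act isometrically on the data. Intersect the translates of $\cU$ and
of its complex conjugate by $x\omega$, $x\in\bbQ$. On the resulting dense
$G_\delta$ set, $(i)$ holds and \eqref{1.6} holds for all $x\in\bbQ$. Since
$q$ is continuous, the set of $x$ satisfying \eqref{1.6} is a $G_\delta$ set.
This proves $(ii)$.
\end{proof}

The same argument applies in every Fr\'echet space $\mathcal{Y}$ which is
invariant under translations and complex conjugation, contains the
trigonometric polynomials as a dense subset, and has continuous inclusions
$\cA_h\subset\mathcal{Y}\subset\cA_0$. This covers $C^\infty(\bbT^d)$ and
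$H^r(\bbT^d)$, $r>d/2$.

\appendix
\section{Two estimates for subharmonic functions}\label{sA}

The first estimate is of a type going back to Carleman and Domar \cite{Do57}.

\begin{lemma}\label{lA.1}
Let $w$ be continuous on $|k|\leq r$ and subharmonic in the interior, and
suppose that $\{w>0\}$ has area at most $A_0>0$. Put $w_+=\max(w,0)$ and
$J=\lfloor r^2/(50A_0)\rfloor$. Then
\begin{equation}
\max_{|k|\leq r/2}w_+(k)\leq2^{-J}\max_{|k|\leq r}w_+(k). \label{A.1}
\end{equation}
\end{lemma}
\begin{proof}
We may assume $J\geq1$. The function $\mu(\rho)=\max_{|k|=\rho}w_+(k)$ is
nondecreasing. Divide $r/2<|k|<r$ into $J$ concentric annuli of width
$2\delta$, where $\delta=r/(4J)$. At least $J/2$ of them meet $\{w>0\}$ in
area at most $2A_0/J$. If $\rho$ is the middle radius of such an annulus, the
sub-mean value inequality on disks of radius $\delta$ gives
\[
\mu(\rho-\delta)\leq\mu(\rho)
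\leq\frac{2A_0}{J\pi\delta^2}\,\mu(\rho+\delta)\leq\tfrac14\,\mu(\rho+\delta).
\]
Combining these inequalities proves \eqref{A.1}.
\end{proof}

\begin{lemma}\label{lA.2}
Let $S\geq2$, and let $f$ be continuous on $S^{-1}\leq|s|\leq S$ and
subharmonic in the interior. Suppose that $f(-1/\ol s)=f(s)$, $|f|\leq M_1$,
and $f(s)+f(-1/s)\leq M_2$. Then
\begin{equation}
f(s)\leq\tfrac12M_2+6M_1S^{-2}, \quad |s|=1. \label{A.2}
\end{equation}
\end{lemma}
\begin{proof}
Let $F\geq f$ be the harmonic function with the same boundary values, and let
$F_l(\rho)$ be its $l$th Fourier coefficient on $|s|=\rho$. Then
\[
F_l(1)=\frac{F_l(S)+F_l(S^{-1})}{S^l+S^{-l}}, \quad l\in\bbZ.
\]
Hence $F_0(1)\leq M_2/2$ and $|F_l(1)|\leq2M_1S^{-|l|}$. The function $F$
inherits the symmetry of $f$, which on the unit circle reads $F(-s)=F(s)$. So
$F_l(1)=0$ for odd $l$, and summing over even $l$ gives \eqref{A.2}.
\end{proof}

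\section{An explicit example}\label{sB}

We conclude by comparing Theorem \ref{t4.3} with the classical modulational
instability of a plane wave.

\begin{example}\label{eB.1}
For $u_*=0$ one may take $u_0=b$, $G=I$, and $\nu=0$. Then
\begin{equation}
u(\theta,t)=ae^{in\cdot\theta+2i(a^2-2\Lambda^2)t}, \quad
\sigma(H)=\bbR\cup[\Lambda-ia,\Lambda+ia], \label{B.1}
\end{equation}
and \eqref{2.2} gives $G_t=e^{i(a^2-2\Lambda^2)t\sigma_3}E(\theta)$. Since
this matrix is unitary, \eqref{4.7} becomes
\begin{equation}
|\psi(\theta,t,e^{i\vartheta})|^2=2\exp\big(t\mu(4a^2-\mu^2)^{1/2}\big),
\quad \mu=2a\cos\vartheta, \; 0<\vartheta<\pi/2. \label{B.2}
\end{equation}
The exponent is the familiar growth rate of a sideband with wave number $\mu$
(cf.\ \cite{AK86}). In a periodic problem only finitely many admissible wave
numbers lie in $(0,2a)$, and none does when $a$ is small. For $d\geq2$ the
numbers $\mu=m\cdot\omega$ are dense in $(0,2a)$ for every $a>0$. This is why
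Theorem \ref{t1.1} has no threshold in the size of the data.
\end{example}

\end{document}
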